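\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\textit{Proof:} }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title[Two infinite stacks in series]
{The asymptotic number of permutations\\ generated by two infinite stacks in series}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the number of permutations of length $n$ generated by two infinite stacks in series is asymptotic to $c_0\kappa^n n^{-\alpha}$, where $c_0>0$ and $\alpha>2$. This is the asymptotic form conjectured by Elvey Price and Guttmann. The proof rests on a description of the factors that cannot occur in a canonical operation sequence.
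\end{abstract}

\maketitle

\section{Introduction}

Let $s_n$ be the number of permutations obtained by sending $1,2,\ldots,n$ through two stacks in series, with no bound on the depth of either. Equivalently, $s_n$ counts the permutations that the two stacks can sort. Our main result, Theorem~\ref{thm:main}, is that
\[
s_n\sim c_0\,\kappa^n\,n^{-\alpha},\qquad c_0>0,\qquad \alpha=1+\pi/\theta>2 .
\]
The growth rate $\kappa$ comes from a maximization over weights on the three moves, and the angle $\theta$ measures the correlation between the heights of the two stacks. We characterize these constants but do not evaluate them numerically.

Knuth showed that one stack gives the Catalan numbers, and went on to ask about stacks in series \cite{Knuth}. When the first stack has depth two, Elder \cite{Elder} found a canonical generating algorithm and a basis of 20 permutations, and Elder, Lee and Rechnitzer \cite{ELR} enumerated the class by an unambiguous context-free language. The basis is infinite for larger finite depths \cite{EG} and for infinite depth \cite{Max}.

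For two infinite stacks, membership can be decided in polynomial time \cite{PR}, but little has been proved about $s_n$. No analogue is known of the functional equations for two stacks in parallel \cite{ABM}. Albert, Atkinson and Linton \cite{AAL} proved that $8.156<\kappa<13.374$. Elvey Price and Guttmann \cite{EPG} computed $s_n$ for $n<20$, proposed the asymptotic form above, and estimated $\kappa=12.45\pm0.15$ and $\alpha=2.5\pm0.3$.

As in \cite{AAL,EPG}, we represent a permutation by a lexicographically extreme sequence of moves. This is a path in a quadrant which avoids infinitely many factors. It interacts with itself at all scales, so the results of Denisov and Wachtel \cite{DW} on random walks in cones do not apply to it. We show that a forbidden factor is essentially a loop in a quadrant, and that long loops are rare enough for the path to satisfy a renewal equation with signed steps. Several tools are adapted from the theory of self-avoiding walks: irreducible blocks and pattern estimates \cite{Kesten}, and the bubble condition and lace expansion \cite{MS}. Here they need no small parameter. Our treatment of overlapping factors follows Anick \cite{Anick}, and the idea of correcting the Brownian harmonic function is from \cite{DW}.

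Section~\ref{sec:prelim} fixes terminology and Section~\ref{sec:forb} describes the forbidden factors. In Section~\ref{sec:crit} we find the quadratic form that determines $\theta$. Section~\ref{sec:renew} derives the renewal equation, and Section~\ref{sec:count} uses it to count permutations.

\section{Preliminaries}\label{sec:prelim}

Call the first stack $A$ and the second $B$. The letter $\rho$ {\em reads} a token from the input onto $A$, the letter $\lambda$ {\em transfers} a token from $A$ to $B$, and $\mu$ {\em outputs} a token from $B$. We let every word act on a machine whose input and stacks initially hold infinitely many distinct tokens. Tokens that start in a stack are {\em old} and the others are {\em new}. A {\em survivor} of a word is a token that it transfers but does not output.

Two words are {\em equivalent}, written $u\equiv v$, if they lead to the same configuration, including the same output. Equivalence respects concatenation, and common prefixes and suffixes can be cancelled. The {\em exit order} of a word lists its output, followed by the final contents of $B$ from the top down. At every moment $B$ is stacked in exit order. If we delete all the moves of some tokens, we obtain a word that treats the remaining tokens as before.

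For a word $x$, let $a^-(x)$ and $b^-(x)$ be the numbers of tokens it removes from the initial contents of $A$ and $B$. Let $a^+(x)$ be the number of new tokens it leaves in $A$, and $b^+(x)$ its number of survivors. These numbers depend only on the equivalence class. Put
\[
\Delta x=(\Delta_1x,\Delta_2x)=(a^+-a^-,\;b^+-b^-),\qquad \sz x=a^-+a^++b^-+b^+ .
\]
Then $\sz{uv}\le\sz u+\sz v$. A {\em descent} is a word with $a^+=0$. Every suffix of a descent is a descent.

We view a word as a path with steps $\rho=(1,0)$, $\lambda=(-1,1)$ and $\mu=(0,-1)$. A {\em closed path} goes from the origin to the origin within the quadrant $\mathbb N^2$. Thus $s_n$ is the number of classes of closed paths of length $3n$. The {\em mirror image} of a word is obtained by reversing it and exchanging $\rho$ with $\mu$. This runs the machine backwards, so it respects equivalence. It exchanges $a^-$ with $b^+$, and $a^+$ with $b^-$.

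A word is {\em canonical} if it is lexicographically least in its class for the order $\mu<\lambda<\rho$. The set $\cW$ of canonical words is closed under taking factors. A word is {\em forbidden} if it is not canonical but its proper factors are. Examples are $\rho\mu$, $\rho\lambda\mu\lambda$ and $\rho\lambda\lambda\mu$.

The symbols $C,c,\eps$ denote positive constants that may change from line to line.

\section{Forbidden words}\label{sec:forb}

\begin{lem}\label{lem:forb}
Let $f\ne\rho\mu$ be forbidden, with canonical form $f'$. Then $f$ begins with $\rho$, $f'$ begins with $\lambda$, and
\begin{enumerate}
\item $a^+(f)=b^-(f)=0$;
\item $f'$ transfers no old token after its first $\rho$;
\item one of $f,f'$ outputs nothing after it first transfers a survivor.
\end{enumerate}
\end{lem}
\pf
The first letters of $f$ and $f'$ differ, by cancellation. A word equivalent to one beginning with $\mu$ must begin with $\rho^j\mu$ for some $j\geq0$. So the first letters are as stated. The minimality of $f$ now gives two facts.
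\begin{itemize}
\item[(M1)] No proper prefix of $f$ is equivalent to a word beginning with $\lambda$.
\item[(M2)] $f$ is the least word in its class that begins with $\rho$.
\end{itemize}
In each part we cut $f=gs$ and $f'=g's'$ just before the same move of the same token.

(1) Suppose a new token is left in $A$, and cut before it is read. Then $g$ and $g'$ are nonempty, read the same tokens, and leave the same contents in $A$. So $g\equiv g'\mu^j$ with $j\geq0$, or $g\mu^j\equiv g'$ with $j\geq1$. The first contradicts (M1). In the second case $g\mu^js'$ contradicts (M2).

Suppose an old token of $B$ is output, and cut there. Then $g$ and $g'$ transfer and output the same tokens. So $g\equiv g'\rho^j$, contrary to (M1), or $g\rho^j\equiv g'$ with $j\geq1$. In the second case the last token read by $g'$ is still in $A$, so $g'\mu$ contains $\rho\mu$. This is impossible.

(2) Cut before the transfer of an old token. Let $N$ and $N'$ be the sets of tokens read by $g$ and $g'$. They are initial segments of the input, and $N\neq\emptyset$. All the tokens read have been transferred, so each set determines the configuration at its cut, by the exit order.

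If $N\subseteq N'$, deleting $N'\setminus N$ from $g'$ gives a word equivalent to $g$, contrary to (M1). If $\emptyset\neq N'\subsetneq N$, deleting $N\setminus N'$ from $g$ gives $g''\equiv g'$. Then $g''s'$ agrees with $f$ up to the first deleted $\rho$, where it has a smaller letter. This contradicts (M2). Hence $N'=\emptyset$.

(3) Cut before the transfer of the lowest survivor. Let $O$ and $O'$ be the sets output by $g$ and $g'$, and suppose that neither is the whole output. The tokens outside $O\cup O'$ are in the same places at the two cuts. If $O\subseteq O'$, delete $O'\setminus O$ from $s$ to get $s''$. Then $g's''\equiv f$, and these words have the same last letter. Cancelling it contradicts (M1).

So $D=O\setminus O'$ is nonempty. Delete $D$ from $s'$ to get $s''\equiv s$. If $s''=s$ then $f$ and $f'$ have the same last letter, contrary to (M1). Since $s$ is canonical, at their first difference $s''$ reads a token $p$ and $s$ does not. Let $\mathsf c$ be the configuration of $f$ at this point, and $\mathsf c'$ that of $f'$ just before it reads $p$. They differ only in that some tokens of $D$, which are next to be output, are still in the stacks in $\mathsf c'$. There is such a token by (M1). One of them is in $A$, since $f'$ avoids $\rho\mu$.

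Let $q_1,\ldots,q_j$ be the tokens outside $D$ that lie above the lowest token of $D$ in $A$, listed from the top. In $f'$ the tokens $p,q_1,\ldots,q_j$ are transferred before $D$ is exhausted. So they exit in the order $q_j,\ldots,q_1,p$, and before every token that is in $B$ in $\mathsf c$. The next letter of $f$ is therefore $\lambda$. After it, as long as some $q_i$ remains in $A$, the word $f$ cannot output. Nor can it read $p$, which would then be stacked above $q_1$. So $f$ continues from $\mathsf c$ with $\lambda^j$.

We reach the same configuration from $\mathsf c'$ by following $f'$ until $D$ is exhausted, deleting $p$ and all later tokens. This replaces a $\rho$ of $f'$ by a smaller letter, a contradiction.
\epf

Consider the following property of a word, and its mirror image.
\begin{itemize}
\item[(A)] A new token is output, later an old token of $A$ is output, and later still an old token is transferred.
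\item[(B)] A survivor is transferred, later a survivor is read, and later still a token is read that will be output.
\end{itemize}
Both depend only on the class. Indeed, making the transfer in (A) before the second output would change the exit order. By Lemma~\ref{lem:forb}, a forbidden word has neither property, and it never leaves an old token above a new one in $B$.

Let $\beta=\rho\lambda\cdot\lambda\lambda\cdot\rho\lambda\mu\cdot\mu\lambda$. This is a descent with property (A), and no two occurrences of it can overlap.

\begin{lem}\label{lem:block}
If $u$ is a canonical descent and $v$ is canonical, then $u\beta v$ is canonical.
\end{lem}
\pf
A forbidden factor $f$ must meet $\beta$, and is not $\rho\mu$. It cannot start at the second $\rho$ of $\beta$, since it transfers an old token and has $b^-=0$. So it starts at or before the first. As $u$ is a descent, the three old tokens of $\beta$ are old for $f$.

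If $f$ contains $\beta$ then it has property (A). If it ends inside $\beta$ after the second letter, it leaves an old token above a new one. It cannot end with $\rho$. So $f=g\rho\lambda$, and deleting the last token read from $f'$ contradicts (M1).
\epf

For $D\geq2$ we define two {\em separators},
\[
\tau_D=\rho^D\lambda\mu^D,\qquad
\tau'_D=(\rho\cdot\rho\lambda\cdot\rho\lambda\cdot\rho\lambda\mu\cdot\rho\lambda\cdot\lambda)\,\beta^D .
\]
Their displacements are $(D-1,1-D)$ and $(-3D,3D+4)$. A {\em context} of a separator $\tau$ is a pair $(u,v)$ such that $u\tau v$ is forbidden.

\begin{lem}\label{lem:sep}
If $u,v$ are canonical and $\tau$ is a separator, then every forbidden factor of $u\tau v$ contains the displayed $\tau$.
\end{lem}
\pf
A factor that starts inside $\tau_D$ and has $b^-=0$ transfers no old token. One that starts before $\tau_D$ and ends inside it has $a^+>0$.

Write $\tau'_D=x\beta^D$. A forbidden factor of $x$ would leave an old token above a new one, so $x$ is a canonical descent. By Lemma~\ref{lem:block}, $\tau'_Dv$ is canonical. A factor that starts in $u$ and ends inside $\tau'_D$ has $a^+>0$ or has property (B).
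\epf

The next lemma says that a long forbidden word can be recognized from its two ends. Let $\omega$ be the canonical form of the descent
\[
\rho^3\cdot\rho\rho\lambda\rho\lambda\lambda\cdot\rho\lambda\mu\cdot
\lambda\lambda\mu\lambda\mu\mu\cdot\lambda\mu\cdot\mu^3 .
\]
With $e$ on top of $A$, it reads $q_1,q_2,q_3,p_1,p_2,p_3,z$ and outputs $z,q_2,q_1,q_3,e,p_1,p_3,p_2$.

\begin{lem}\label{lem:local}
Suppose that $f=u\rho x\omega v$ is forbidden and $a^\pm(x)=0$. If $\tilde x$ has the same values of $a^\pm,b^\pm$ as $x$, then $u\rho\tilde x\omega v$ is not canonical.
\end{lem}
\pf
The displayed $\rho$ reads $e$. Consider the moment at which $f'$ outputs $z$. The exit order shows that the $q_i$ are not all in $B$, and that some $p_j$ is in $B$. If $e$ or $q_1$ were in $B$, it would have been transferred before $p_j$ was read, and would exit after $p_j$. So both are still in $A$.

It follows that $f'$ transfers every token read by $x$ before it reads $q_1$. For tokens output by $x$, this is because they exit before $z$. A survivor of $x$ left between $e$ and $q_1$ in $A$ would be stacked above $p_j$, although it exits after $p_j$.

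A word avoiding $\rho\mu$ never reads while its next output is in $B$. So when $f$ or $f'$ reads $e$, its output is the longest initial segment of the exit order made of tokens that are old or already read. The same holds when it reads $q_1$. Hence $f'=u'\rho x'v'$, where $x'\equiv x$ moves the same tokens as $x$ and starts with the same output.

Replace both $x$ and $x'$ by $\tilde x$. This changes the output, the top of $B$ and the remaining input in the same way in the two words, so they stay equivalent. One begins with $\rho$ and the other with $\lambda$.
\epf

\section{Critical weights}\label{sec:crit}

Give the letters positive weights $w_\rho,w_\lambda,w_\mu$, extended multiplicatively to words and additively to sets of words. The weight $Z_n$ of the canonical words of length $n$ is submultiplicative. So $w(\cW)<\infty$ if and only if some $Z_n<1$, and the set of such weights is open. It is also bounded, logarithmically convex, and symmetric in $w_\rho$ and $w_\mu$.

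From now on $w$ is a point in its closure that maximizes $w_\rho w_\lambda w_\mu$, chosen with $w_\rho=w_\mu$. Mirror images then have equal weights. For a set or signed sum of words $\mathcal Z$ write
\[
\widehat{\mathcal Z}(t,X,Y)=\sum_{x\in\mathcal Z}w(x)\,t^{|x|}X^{\Delta_1x}Y^{\Delta_2x},
\]
and put $M=\widehat{\cW}$. The variables $X,Y$ change the weights without changing their product. Hence $M(t,1,1)<\infty$ for $0<t<1$, while
\begin{equation}\label{eq:crit}
Z_n\geq1\ \text{ for all } n,\qquad M(1,X,Y)=\infty\ \text{ for all }X,Y>0 .
\end{equation}

Let $\cE$ be the set of canonical words with $a^\pm=0$, and let $\cU$ consist of the words $\rho x$ where $x\in\cE$ does not begin with $\mu$. Let $\cC$ be the set of canonical descents that are not of the form $u\beta v$ with $u$ a descent. It contains $\cE$, all words without $\rho$, and all canonical descents without property (A).

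\begin{lem}\label{lem:ladder}
There is a unique factorization $\cW=(\cC\beta)^*\,\cC\,\cU^*$. Moreover:
\begin{enumerate}
\item $\sum_{x\in\cC}w(x)e^{\eps a^-(x)}<\infty$, and $w_\lambda+w_\mu<1$;
\item $w(\cC\beta)=w(\cU)=1$;
\item the canonical words with given values of $a^-$ and $a^+$ have weight at most $C$, and so do those with given $b^-$ and $b^+$.
\end{enumerate}
\end{lem}
\pf
Cut a canonical word before each $\rho$ whose token stays in $A$. This gives a descent followed by words of $\cU$. Every such product is canonical by Lemma~\ref{lem:forb}(1). By Lemma~\ref{lem:block} the canonical descents are $(\cC\beta)^*\cC$.

Letting $t\to1$ gives $w(\cC\beta)\le1$ and $w(\cU)\le1$. In particular the words without $\rho$ have finite weight. The weight of the words of $\cC$ with $a^-=k$ is summable, and it is submultiplicative in $k$ (cut after the transfer of an old token). So it decays exponentially, which proves (1).

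If either weight in (2) were less than $1$, moving $X$ slightly would make both less than $1$, contrary to (\ref{eq:crit}). Finally, the weight of the descents with $a^-=k$ is a renewal sequence convolved with a summable one, so it is bounded. This and its mirror image give (3).
\epf

A {\em link} is a nonempty word $\gamma$ such that $u\gamma$ is forbidden for some nonempty descent $u$. Let $\cL$ be the set of links.

\begin{lem}\label{lem:tails}
The following sums are bounded, uniformly in $j\geq0$ and in the separator $\tau$:
\[
\sum_{f\text{ forbidden}}w(f)e^{\eps\sz f},\qquad
\sum_{\gamma\in\cL}w(\gamma)e^{\eps a^-(\gamma)},\qquad
\sum_{\gamma\in\cL,\ b^-(\gamma)=j}w(\gamma)e^{\eps b^+(\gamma)},
\]
\[
\sum_{a^+(u)=j}w(uv)e^{\eps a^-(u\tau v)},\qquad
\sum_{b^-(v)=j}w(uv)e^{\eps b^+(u\tau v)} .
\]
The last two are taken over the contexts $(u,v)$ of $\tau$.
\end{lem}
\pf
By Lemma~\ref{lem:ladder}(1), $we^{\eps a^-}$ is summable over the classes of descents without (A). By symmetry, $we^{\eps b^+}$ is summable over the classes with $b^-=0$ and without (B). Distinct forbidden words are inequivalent by (M2), so the first sum is finite by the Cauchy--Schwarz inequality.

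A factor of a forbidden word cannot have (A) if it is preceded by a descent, and cannot have (B) if it is followed by a word with $b^-=0$. This bounds the second sum. For the third, cut $\gamma$ after it last outputs an old token of $B$, and apply Lemma~\ref{lem:ladder}(3) to the first part.

For the fourth, write $u=u'u''$ with $u'$ a descent and $u''\in\cU^j$. Write $v=v''v'$, where $v''$ is the shortest prefix making $u\tau v''$ a descent. Then $v''$ is a descent and $a^-(v'')$ is determined by $j$. The descents $u'$ and $v'$ do not have (A). At most one old token of $u\tau v$ is transferred inside $\tau$, since two would give (A). So $a^-(u\tau v)\le a^-(u')+a^-(v')+1$, and the bound follows.

The fifth sum is treated in mirror image. At most one survivor is transferred inside $\tau$, since two would give (B).
\epf

The weights on $\cU$ form a probability distribution, and we need to know how its words change the height of $B$. Put $H(Y)=\widehat{\cU}(1,1,Y)$ and $X_+(Y)=1/H(Y)$. Let $X_-(Y)$ be the root near $1$ of $\widehat{\cC\beta}(1,X,Y)=1$, when it exists.

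\begin{lem}\label{lem:heavy}
$H(Y)=\infty$ for every positive $Y\neq1$.
\end{lem}
\pf
Otherwise $H$ is finite and continuous on a closed interval with endpoint $1$. After shrinking the interval, the same holds for $\widehat{\cE}(1,1,Y)$. By the submultiplicativity used above, $\widehat{\cC}(1,X,Y)$ then converges for $X,Y$ near $1$ with $Y$ in this interval. So $X_-$ is defined there.

By (\ref{eq:crit}) we have $X_-\geq X_+$. As functions of $\log Y$, the function $\log X_-$ is convex and $\log X_+$ is strictly concave. So there are $Y$ arbitrarily close to $1$ with $X_->X_+$. Choose $X\neq Y$ strictly between these roots. Choose $t<1$ so close to $1$ that the weights $\tilde w(x)=w(x)t^{|x|}X^{\Delta_1x}Y^{\Delta_2x}$ satisfy
\[
r=\tilde w(\cU)>1,\qquad \tilde w(\cC\beta)>1 .
\]
The canonical descents with $a^-=k$ then have $\tilde w$-weight of exact order $r_1^k$, for some $r_1>1$.

Fix a separator $\tau$ and a large $J$. Consider the words $u\tau v$ where $u\in\cU^J$ and $v$ is a canonical descent with $a^-(v)=J+\Delta_1\tau$. They all have $a^\pm=0$. If one is not canonical, Lemma~\ref{lem:sep} gives $u=u_0u_1$ and $v=v_1v_0$ with $f=u_1\tau v_1$ forbidden. Here $u_0\in\cU^i$ for some $i\le J+a^-(f)$ determined by $u_1$, and $v_0$ is a descent with $a^-(v_0)=a^-(v)-a^-(v_1)$. So the proportion of non-canonical words, by weight, is at most
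\[
C\sum_{(u_1,v_1)}\tilde w(u_1v_1)\,r^{a^-(f)}
=CX^{-\Delta_1\tau}Y^{-\Delta_2\tau}\sum_{(u_1,v_1)}w(u_1v_1)\,t^{|u_1v_1|}\Big(\frac rX\Big)^{a^-(f)}Y^{b^+(f)} .
\]
Since $r,X,Y$ are close to $1$, Lemma~\ref{lem:tails} bounds the last sum by $C/(1-t)$, uniformly in $\tau$. The factor in front tends to $0$ along $\tau_D$ if $X>Y$, and along $\tau_D'$ if $X<Y$.

For a suitable $\tau$, then, the words of $\cE$ with a marked position have $\tilde w$-weight at least $c(rr_1)^J$ for all large $J$. But this weight is finite, because $t<1$ and $\widehat{\cE}(1,1,Y)<\infty$.
\epf

We now record two identities between formal sums of words. For canonical $v$ let $\cW_v=\{x: vx\in\cW\}$. Let $\Gamma(v)$ be the set of words in $\cW\setminus\cW_v$ whose proper prefixes lie in $\cW_v$. Then
\begin{equation}\label{eq:one}
\cW_v=\cW-\sum_{\gamma\in\Gamma(v)}\gamma\,\cW_\gamma .
\end{equation}
Each $\gamma$ is a proper suffix of a forbidden word, and so is a descent. If $v$ is a descent then $\gamma$ is a link and $b^-(\gamma)\le b^+(v)$.

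Next let $v$ be a canonical descent and $N\geq1$. Read a word of $\cW_v$ until $b^-$ exceeds $b^+(v)$, or $N$ letters have been read, or the word ends. Let $\cP_1,\cP_2,\cP_0$ be the sets of prefixes obtained in these three cases, with earlier cases taking priority. By Lemma~\ref{lem:forb}(1), any canonical word may follow a word of $\cP_1$. Applying (\ref{eq:one}) after $\cP_2$ gives
\begin{equation}\label{eq:two}
\cW_v=\cP_0+(\cP_1+\cP_2)\cW-\sum_{x\in\cP_2}\ \sum_{\gamma\in\Gamma(vx)}x\gamma\,\cW_\gamma .
\end{equation}
Each word $x\gamma$ in the last sum is of one of two kinds:
\begin{itemize}
\item[(K1)] $x\gamma=x_0f$ with $f$ forbidden, $x_0$ canonical, $b^-(x_0)\le b^+(v)$ and $|x_0|<N<|x_0|+|f|$;
\item[(K2)] $x\gamma$ is a link of length greater than $N$ with $b^-\le b^+(v)$.
\end{itemize}
In these cases $b^+(\gamma)$ is at most $b^+(f)$ and $b^+(x\gamma)$ respectively.

When $v$ is empty, $\cP_1$ increases with $N$ to a set $\cV$ which contains $\mu$, $\lambda\mu\mu$ and $\rho\lambda\mu\mu$. Products of words of $\cV$ are canonical and factor uniquely, so $w(\cV)\le1$.

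For $|Y|=1$ and $(X,Y)$ near $(1,1)$, the limit of $1/M$ as $t\to1$ is
\[
K(X,Y)=\big(1-XH(Y)\big)\big(1-\widehat{\cC\beta}(1,X,Y)\big)\big/\,\widehat{\cC}(1,X,Y).
\]
This expression is bounded, and is analytic in the complex variable $X$.

\begin{lem}\label{lem:analytic}
$K$ extends to an analytic function of both variables near $(1,1)$.
\end{lem}
\pf
Fix a small $\eta>0$. We work in the ring of series $\sum c_{nij}t^nX^iY^j$ with finite norm $\sum|c_{nij}|e^{\eta(|i|+|j|)}$. Put $M_v=\widehat{\cW}_v$ and $\varpi(v)=e^{2\eta b^+(v)}$. If $v$ is a canonical descent and $\gamma\in\Gamma(v)$ then
\[
\|\widehat\gamma\|\,\varpi(\gamma)/\varpi(v)\le w(\gamma)e^{\eta(a^-(\gamma)+3b^+(\gamma)-b^-(\gamma))},
\]
which is summable over $\cL$ by Lemma~\ref{lem:tails}. Choose a finite set of links outside which the sum is less than $1/2$, and let $\cL_0$ be this set together with the empty word. Iterating (\ref{eq:one}) gives
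\[
M_v=\sum_{u\in\cL_0}c_{vu}M_u,\qquad \|c_{vu}\|\le C\varpi(v),
\]
for every canonical descent $v$. Substitute this in (\ref{eq:two}) for all $v\in\cL_0$ and all $N$. We obtain a system of linear equations over our ring in the finitely many unknowns $M_u$.

At $t=1$ the coefficients are analytic near the torus $|X|=|Y|=1$. We claim that the system has full rank over their field of fractions. If not, Cramer's rule gives a nonzero solution $(\psi_u)$ of the homogeneous system whose entries have summable Laurent coefficients. Put $\psi_\gamma=\sum_u c_{\gamma u}\psi_u$, so that
\[
\psi_v=(\widehat{\cP}_1+\widehat{\cP}_2)\psi_\emptyset-\sum\widehat{x\gamma}\,\psi_\gamma\qquad(v\in\cL_0).
\]

Average this over $1\le N\le N_0$ and extract one coefficient. By Lemma~\ref{lem:ladder}(3), the canonical words with $b^-\le b^+(v)$ and a given displacement have bounded weight. So $\cP_2$ contributes $O(1/N_0)$, and the terms (K1) contribute at most
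\[
\frac C{N_0}\sum_f w(f)\varpi(f)\min(|f|,N_0),
\]
which tends to $0$. The terms (K2) are bounded by the tail of a convergent series. Hence $\psi_v=(\lim_N\widehat{\cP}_1)\psi_\emptyset$. For empty $v$ this says that $(1-\widehat{\cV})\psi_\emptyset=0$. As $|\widehat{\cV}|<1$ on the torus when $X\neq1$, we get $\psi_\emptyset=0$. Then every $\psi_v=0$, which proves the claim.

Cramer's rule now gives $D_1M=D_2$ in our ring, where $D_1$ does not vanish identically at $t=1$. Letting $t\to1$ shows that $K=D_1/D_2$ is a quotient of analytic germs at $(1,1)$. Write it in lowest terms and suppose that the denominator vanishes at $(1,1)$. By Weierstrass preparation, either the denominator is divisible by $Y-1$, or for each $Y\neq1$ near $1$ it has a root $X$ near $1$ at which the numerator is nonzero. Both contradict the boundedness of $K$ for $|Y|=1$.
\epf

\begin{lem}\label{lem:cauchy}
There are a positive definite quadratic form $Q$, and real constants $c_1>0$ and $c_2$, such that
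\begin{align*}
K(e^{i\xi_1},e^{i\xi_2})&=Q(\xi)+O(|\xi|^3),\\
\log H(e^{i\xi_2})&=-c_1|\xi_2|+ic_2\xi_2+O(\xi_2^2).
\end{align*}
\end{lem}
\pf
The function $K(X,1)$ has a double zero at $X=1$. For $|Y|=1$ the nearby zeros are $X_\pm(Y)$. By Weierstrass preparation, $\log X_++\log X_-$ and $\delta=(\log X_+-\log X_-)^2$ are analytic in $s=\log Y$. Their Taylor coefficients are real, by complex conjugation.

For $s=i\xi_2$ we have $|X_-|\le1$. We also have $|H|\le1-c\xi_2^2$, since $\cU$ contains $\rho$ and $\rho\rho\lambda$. So
\begin{equation}\label{eq:re}
\operatorname{Re}(\log X_+-\log X_-)\geq c\xi_2^2 ,
\end{equation}
and $\delta$ vanishes at $0$ to order at most $4$.

Suppose that $\delta(s)>0$ for small real $s$ of one sign. Then $\sqrt\delta$ has a branch on the corresponding half-disc that is real on the real axis. By conjugation, one choice of sign makes it equal to $\log X_+-\log X_-$ on both halves of the diameter. So $H$ continues analytically to one side of the unit circle near $1$, say the outside. The part of $H$ with negative exponents is analytic outside the circle. By Morera's theorem the other part is therefore analytic at $1$, and by Pringsheim's theorem it converges beyond $1$. This contradicts Lemma~\ref{lem:heavy}.

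So $\delta$ is negative on both sides of $0$, and its leading term is $-cs^2$ or $-cs^4$. The second contradicts (\ref{eq:re}). The first gives the expansion of $H$, and shows that $K$ has no linear part and a definite quadratic part. Its sign is found by setting $Y=1$.
\epf

\section{A renewal equation}\label{sec:renew}

By Lemma~\ref{lem:cauchy}, the height of $B$ along a product of words of $\cU$ is a random walk attracted to a Cauchy law. We use this to show that long loops are rare.

\begin{lem}\label{lem:pairs}
Let $m\geq1$, $j\geq0$ and $E\in\mathbb Z^2$. The pairs of canonical words $(u,v)$ with
\[
a^+(u)=j,\qquad a^-(u),\,b^-(u),\,a^+(v)\le m,\qquad \Delta u+\Delta v=E
\]
have weight at most $Cm^C(1+j)^{-1-\eps}$. If $|E|\le m$, this remains true when each pair is counted with a factor $(1+|uv|)^\sigma$, for some $\sigma>0$.
\end{lem}
\pf
Let $S_j$ be the value of $\Delta_2$ on a random word of $\cU^j$. By Lemma~\ref{lem:cauchy} and Fourier inversion, $S_j$ takes each value with probability at most $C/j$. Also $\mathbb P(S_j\geq0)$ has a limit less than $1$. The Sparre Andersen identity \cite[Vol.~II, XII.7]{Feller},
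\[
\sum_{j\geq0} t^j\,\mathbb P(S_1,\ldots,S_j\geq0)=\exp\sum_{j\geq1}\frac{t^j}{j}\,\mathbb P(S_j\geq0),
\]
then gives $\mathbb P(S_1,\ldots,S_j\geq0)\le Cj^{-\eps}$. To stay at or above $-k$ for $j$ steps, one of the first $k+1$ descending ladder times must exceed $j/(k+1)$. Taking a small power of the resulting bound, this event has probability at most $C(1+k)^{1/4}j^{-\eps}$.

We also need a moment of the lengths. At $X=Y=1$ we have $1-\widehat{\cC\beta}\geq c(1-\widehat{\cU})$, because $\cE\subseteq\cC$. As $M\geq1/(1-t)$, the factorization of $\cW$ gives $1-\widehat{\cU}\le C\sqrt{1-t}$. So $|x|^{1/3}$ has finite weighted sum over $\cU$ and over $\cE$. A canonical word splits into $a^-+a^++1$ words of $\cE$ separated by single letters. Marking one of them and using Lemma~\ref{lem:ladder}(3) shows that
\begin{equation}\label{eq:third}
\sum w(x)(1+|x|)^{1/3}\le C(1+a^-+a^+)
\end{equation}
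over the canonical words with given $a^\pm$.

The possible words $v$ have total weight $O(m^2)$, and each determines $\Delta u$. Write $u=u'u''$ with $u'$ a descent and $u''\in\cU^j$, and divide the $j$ blocks into thirds. In the first third the walk $S$ stays at or above $-m-|u'|$. Given everything else, either of the other thirds has the required displacement with probability at most $C/j$. Summing over $u'$ by (\ref{eq:third}) proves the first claim.

For the second, bound $(1+|uv|)^\sigma$ by the sum of the corresponding terms for $u'$, $v$ and the three thirds. For each term, take the factor $C/j$ from a third that is not involved. By (\ref{eq:third}) and H\"older's inequality the extra factor costs at most $Cm^C(1+j)^{3\sigma}$ and a halving of $\eps$. Now take $\sigma$ small.
\epf

\begin{lem}\label{lem:moments}
For some $\sigma\in(0,1/2)$ the following hold.
\begin{enumerate}
\item The sum of $w(x)|x|^{1+\sigma}e^{\eps(a^-(x)+b^+(x))}$ is finite over the forbidden words, and is at most $C(1+j)^C$ over the links with $b^-=j$.
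\item The total weight $\Theta_D$ of the contexts of $\tau_D$ tends to $0$ as $D\to\infty$.
\item $M(t,1,1)\le C/(1-t)$ for $0<t<1$.
\item For fixed $L$, the weight of the canonical words of length $N$ with $b^-\le L$ tends to $0$ as $N\to\infty$.
\end{enumerate}
\end{lem}
\pf
(1) Cut a word at each of its positions. Lemma~\ref{lem:pairs} bounds the sum of $w(x)|x|^{1+\sigma}$ over the classes with $\sz x\le m$ by $Cm^C$. Combine this with Lemma~\ref{lem:tails} by H\"older's inequality, decreasing $\sigma$ and $\eps$.

(2) Consider the contexts for which $u\tau_Dv$ has $a^-=k$ and $b^+=l$. By Lemmas~\ref{lem:tails} and \ref{lem:pairs}, those with $a^+(u)=j$ have weight at most
\[
C\min\{e^{-\eps k},\ (1+k)^C(1+j)^{-1-\eps}\} .
\]
The sum over $j$ is exponentially small in $k$. By the mirror argument, the weight of these contexts is also exponentially small in $l$. These bounds are uniform in $D$. For fixed $k,l,j$ the weight tends to $0$: the words $v$ have bounded weight, while $u$ lies in a fixed set of finite weight and $|u|\geq D-1$. Now apply dominated convergence.

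(3) Choose $D$ with $\Theta_D<1/2$. Counting canonical words with a marked copy of $\tau_D$ gives $\partial_tM\geq cM^2$ for $t\geq1/2$, by Lemma~\ref{lem:sep}. Integrate this from $t$ to $1$.

(4) By symmetry we may count words with $a^+\le L$. Since $H(e^{i\xi_2})$ is not differentiable at $0$, the length has infinite mean on $\cU$, and hence on $\cC\beta$. The claim follows from the renewal theorem \cite[Vol.~I, XIII]{Feller}.
\epf

For a signed sum of words define the submultiplicative norm
\[
\Big\|\sum c_xx\Big\|=\sum|c_x|\,w(x)\,(1+\eta|x|)^{1+\sigma}e^{\eta\sz x}.
\]

\begin{lem}\label{lem:renew}
For some $\eta>0$ there are signed sums $\cR,\cS$ of finite norm with
\begin{equation}\label{eq:renew}
\cW=\cR+\cS\,\cW,\qquad w(\cR)>0 .
\end{equation}
They can be chosen so that the total absolute weight of $\cS-\cV$ is arbitrarily small. For every canonical $v$ there are also $\cR_v,\cS_v$ of finite norm with $\cW_v=\cR_v+\cS_v\cW$.
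\end{lem}
\pf
Put $\varpi(v)=e^{\eps b^+(v)/2}$, with $\eps$ as in Lemma~\ref{lem:moments}(1), and let $\eta\le\eps/4$. For each canonical descent $v$ we choose one of (\ref{eq:one}) and (\ref{eq:two}), so that the norms of the coefficients of the $\cW_\gamma$, multiplied by $\varpi(\gamma)$, sum to at most $\varpi(v)/2$.

For (\ref{eq:one}) this sum is at most $C(1+b^+(v))^Ce^{\eps b^+(v)/4}$. That suffices when $b^+(v)$ exceeds some constant $L$. When $b^+(v)\le L$ we use (\ref{eq:two}). Let $z_j$ be the weight of the canonical words of length $j$ with $b^-\le L$. At $\eta=0$ the sum is at most
\begin{equation}\label{eq:small}
\sum_{j<N}z_j\sum_{|f|>N-j}w(f)\varpi(f)\ +\sum_{\gamma\in\cL,\ b^-(\gamma)\le L,\ |\gamma|>N}w(\gamma)\varpi(\gamma).
\end{equation}
This tends to $0$ as $N\to\infty$, by Lemma~\ref{lem:moments}(1) and (4). Fix $N$ making it less than $1/4$. By dominated convergence the required bound holds for small $\eta>0$, uniformly in $v$.

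Iterating the chosen identities gives $\cR_v,\cS_v$ of norm $O(\varpi(v))$ for all canonical descents. For other $v$, apply (\ref{eq:one}) once first. Its coefficients are forbidden words with at most $|v|$ letters removed, so the norms remain finite.

Finally apply (\ref{eq:two}) to the empty word with a new value of $N$, and substitute for each $\cW_\gamma$. We have $w(\cP_0)\geq1$. As $N\to\infty$, the set $\cP_1$ increases to $\cV$, while $w(\cP_2)$ and (\ref{eq:small}) tend to $0$.
\epf

The mirror images of the canonical words form a second set of class representatives closed under factors. Its forbidden words are the mirror images of ours. The proof of Lemma~\ref{lem:renew}, including the bounds on links, uses only Lemma~\ref{lem:forb}(1), the absence of (A) and (B), and estimates for classes. So the lemma also holds for the mirror images.

Let $\zeta(x)$ be $w(x)$ times the coefficient of $x$ in $\cS$. From $(1-\widehat{\cS})M=\widehat{\cR}$ and Lemma~\ref{lem:cauchy} we get
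\begin{equation}\label{eq:steps}
\sum\zeta(x)=1,\qquad \sum\zeta(x)\Delta x=0,\qquad
\tfrac12\sum\zeta(x)(\xi\cdot\Delta x)^2=w(\cR)Q(\xi).
\end{equation}
By Lemma~\ref{lem:moments}(3), the mean length $\ell=\sum\zeta(x)|x|$ is positive. Hence
\begin{equation}\label{eq:symbol}
|1-\widehat{\cS}(t,e^{i\xi_1},e^{i\xi_2})|\geq c\,(|1-t|+|\xi|^2)
\end{equation}
for $|t|\le1$ and $(t,\xi)$ near $(1,0)$.

There are three points $(t,\xi)$ that leave the weight of each letter unchanged. They reflect the congruence $|x|\equiv\Delta_1x-\Delta_2x\pmod 3$, and we identify them. At all other points $\widehat{\cV}\neq1$, because $\cV$ contains $\mu$, $\lambda\mu\mu$ and $\rho\lambda\mu\mu$. So outside any neighborhood of $(1,0)$, a second choice of $\cS$ keeps $1-\widehat{\cS}$ bounded away from $0$.

\begin{lem}\label{lem:free}
We have $Z_n\le C$. The canonical words of length $n\geq1$ with a given displacement have weight at most $C/n$. Those of length at most $n$ with $|\Delta x|\geq r\sqrt n$ have weight at most $Cne^{-cr}$.
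\end{lem}
\pf
Put $d=|1-t|+|\xi|^2$. The preceding bounds give $|\partial_tM|\le Cd^{-2}$, and Cauchy's formula on $|t|=1-1/n$ gives $Z_n\le C$.

If $|t|=1$ and $|\xi|^2\geq1/n$, rotating $t$ by $\pi/n$ changes $\partial_tM$ by at most $Cn^{-\sigma}d^{-2}+Cn^{-1}d^{-3}$. Hence
\[
|[t^n]M|\le Cn^{-\sigma}(n|\xi|^2)^{-1}+C(n|\xi|^2)^{-2}.
\]
Integrating over $\xi$, and using $Z_n\le C$ when $|\xi|^2<1/n$, gives the second claim.

Now let $(X,Y)=(e^{s_1},e^{s_2})$ with $s$ real and small. For real $t\le1$ near $1$ we have $1-\widehat{\cS}\geq\ell(1-t)/2-C|s|^2$. By Pringsheim's theorem $M$ converges at $t=1-C'|s|^2$ for a large constant $C'$, and is $O(|s|^{-2})$ there. Take $|s|=n^{-1/2}$.
\epf

\section{Counting closed paths}\label{sec:count}

Choose linear coordinates in which $Q(\partial)$ is the Laplacian, and let $|P|$ be the Euclidean norm in these coordinates. The quadrant becomes a sector of angle $\theta\in(0,\pi)$. Put $\nu=\pi/\theta>1$, and let $h=r^\nu\sin\nu\vartheta$ in polar coordinates on the sector. This function is harmonic, positive inside and zero on the boundary. For $P=(P_1,P_2)\in\mathbb N^2$ put $d(P)=\min(P_1,P_2)$.

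Let $W_n(P,R)$ be the weight of the canonical words of length $n$ that go from $P$ to $R$ within the quadrant. Put $m_n(R)=\sum_PW_n(P,R)$. Cutting off the last $N$ letters and using Lemmas~\ref{lem:free} and \ref{lem:ladder}(3), we obtain
\begin{equation}\label{eq:occ}
m_n(R)\le Cm_N(R)\ \ (n\geq N),\qquad
\sum_{n\geq N}\ \sum_{d(P)=j}W_n(P,R)\le C(1+j)\,m_N(R).
\end{equation}
By Lemma~\ref{lem:free}, displacements greater than $N^{1/2+\eps}$ in $O(N)$ steps contribute less than any power of $N$. We discard them without further comment.

\begin{lem}\label{lem:upper}
For $n\geq1$ we have $m_n(R)\le C(1+|R|)^\nu n^{-\nu/2}$ and
\[
W_n(P,R)\le C(1+|R|)^\nu\,n^{-1-\nu/2}\min\{1,\ (1+|P|)^\nu n^{-\nu/2}\}.
\]
There is a constant $V>0$ such that
\begin{equation}\label{eq:mass}
-\frac1N\sum_{n,P}\chi'(n/N)\,W_n(P,0)\,h(P)\longrightarrow V
\end{equation}
for every smooth compactly supported $\chi$ on $[0,\infty)$ that equals $1$ near $0$. Also
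\begin{equation}\label{eq:tight}
\sum_{2N\le n\le3N}\ \sum_PW_n(P,0)\,h(P)\,|P|^2\le CN^2 .
\end{equation}
\end{lem}
\pf
For a function $\varphi$ on $\mathbb N\times\mathbb N^2$ define
\[
\Lambda\varphi(n,P)=\varphi(n,P)-\sum_x\zeta(x)\,\varphi(n+|x|,P-\Delta x),
\]
where the sum is over the words $x$ that can end at $P$ within the quadrant. These include all $x$ with $\sz x\le d(P)$. By (\ref{eq:renew}), $\sum W_n(P,R)\Lambda\varphi(n,P)$ equals the weighted sum of $\varphi(|x|,R-\Delta x)$ over the terms of $\cR$ that can end at $R$.

Take $\varphi=\chi(n/N)h(P)$. At first let $\chi$ decrease from $1$ on $[0,1]$ to $0$ on $[4,\infty)$, with $\chi'<0$ on $[2,3]$. Expand $h$ to third order for the words with $\sz x\le d(P)/2$, and bound the other words by their exponential tail. Using (\ref{eq:steps}) and $|\nabla^jh|\le C|P|^{\nu-j}$, we find for $n<4N$ that
\begin{equation}\label{eq:error}
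\Big|\Lambda\varphi+\frac\ell N\chi'h\Big|\le
C(1+|P|)^{\nu-1}\Big(\frac1{(1+d(P))^2}+\frac1N\Big)+C\frac{(1+|P|)^\nu}{N^{1+\sigma}} .
\end{equation}
For larger $n$ the left side is zero.

Put $N_0=\lceil(1+|R|)^2\rceil$ and $y_N=m_N(R)(N/N_0)^{\nu/2}$. Let $N$ and $N'$ range over the numbers $4^jN_0$. Let $U_N$ be the left side of (\ref{eq:mass}) with $R$ in place of $0$. Sum (\ref{eq:error}) against $W_n(P,R)$, applying (\ref{eq:occ}) on each range $N'\le n<4N'$ and on $n<N_0$. This gives
\begin{equation}\label{eq:U}
\ell\,U_N=w(\cR)h(R)+O\Big(N_0^{\nu/2}\sum_{N'\le N}(1+y_{N'})\,N'^{-\sigma/2}\Big).
\end{equation}

Conversely, $h(P)\geq c\,d(P)^\nu$. Separate the points with $d(P)<\delta\sqrt N$ and sum over $2N\le n\le3N$. For $N\geq\delta^{-2}$, (\ref{eq:occ}) gives
\[
m_{4N}(R)\le C\delta^2m_N(R)+C_\delta N^{-\nu/2}U_N .
\]
With $\delta$ small and fixed, it follows that
\[
y_{4N}\le\tfrac12y_N+C+C\sum_{N'\le N}y_{N'}N'^{-\sigma/2}.
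\]
Since $\sum N'^{-\sigma/2}$ converges, $y_N$ is bounded uniformly in $N$ and $R$. This is the bound on $m_n$. The bound on $W_n$ follows by cutting a word into thirds, using Lemma~\ref{lem:free} on the middle third and symmetry on the first.

The right side of (\ref{eq:error}), with $n+1$ in place of $N$, is now summable against $W_n(P,R)$. By dominated convergence, $U_N$ tends to a limit $V(R)$ along all integers $N$, and the limit is the same for every $\chi$ in the statement. By (\ref{eq:U}), $V(R)>0$ when $R$ is far out on the diagonal. Appending a fixed path from $R$ to $0$ is injective on classes, so $V=V(0)>0$.

For (\ref{eq:tight}), repeat the computation with $h|P|^2$ in place of $h$. Its Laplacian is $(4\nu+4)h$, which contributes $O(N)$ because $U_N$ is bounded. The errors contribute $o(N)$.
\epf

Let $k_s(P,P')$ be the heat kernel of $\ell\,\partial_s=w(\cR)Q(\partial)$ in the quadrant, with zero boundary values. As $P'\to0$, the ratio $k_s(P,P')/h(P')$ converges locally uniformly to
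\[
k_s(P)=c\,s^{-1-\nu}h(P)e^{-c'|P|^2/s},\qquad\text{where } \int k_sh=1 ;
\]
see \cite[Lemma 18]{DW}. Below, functions of $(n,P)$ are defined on the lattice $n\equiv P_2-P_1\pmod3$, and are extended as step functions on its cells.

\begin{lem}\label{lem:limit}
Fix words $x$ and $y$. Let $W_n^{x,y}(P)$ be the part of $W_n(P,0)$ coming from words that begin with $x$ and end with $y$. Then
\[
N^{1+\nu/2}\,W^{x,y}_{Ns}(\sqrt N P)
\]
converges to a constant multiple of $k_s(P)$, boundedly and in $L^1$, on each strip $0<s_1\le s\le s_2$. The constant is positive when $x$ and $y$ are empty. The same holds for words from $0$ to $P$, with the coordinates of $P$ exchanged.
\end{lem}
\pf
First let $x$ be empty. Keeping only the words that end with $y$ in (\ref{eq:renew}) gives an equation with the same $\cS$ and another $\cR$ of finite norm. So (\ref{eq:mass}) holds for these words, with some constant $V_y\geq0$. The upper bounds are inherited from $W_n$.

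We begin with compactness. Let $F=N^{1+\nu/2}W^{x,y}$, and write
\[
SF(n,P)=\sum_u\zeta(u)F(n-|u|,P+\Delta u).
\]
Let $\varphi$ be smooth with compact support in positive time and the open quadrant, and put $\varphi_N(n,P)=\varphi(n/N,P/\sqrt N)$. On the support of $\varphi_N$, the difference $F-SF$ is smaller than any power of $N$. For $|P|\geq c\sqrt N$ we have $F=O(N^{\sigma/2})$ at all times, by Lemmas~\ref{lem:free} and \ref{lem:upper}. So the terms with $|u|>cN$ or $\sz u>c\sqrt N$ contribute $o(1/N)$ there. Taylor's formula for $\varphi$ now gives
\[
(1-S)(\varphi_NF)=-\frac1{\sqrt N}\sum_u\zeta(u)\,\Delta u\cdot\big((\nabla\varphi)_NF\big)(n-|u|,P+\Delta u)+\frac GN,
\]
where $G$ is bounded in the rescaled $L^2$ norm.

Take Fourier transforms. By (\ref{eq:steps}) the sum over $u$ has multiplier $O(|1-t|+|\xi|)$. By (\ref{eq:symbol}), the transform of $\varphi_NF$ therefore has norm $O(T^{-1/2})$ on the region $T/N\le|1-t|+|\xi|^2\le c$. At higher frequencies its norm is $O(N^{-1/2})$, by the second choice of $\cS$. The Kolmogorov--Riesz criterion shows that the rescaled functions $F$ are precompact in $L^2_{\rm loc}$. By (\ref{eq:occ}) and (\ref{eq:tight}) no mass escapes to the boundary or to infinity, so they are precompact in $L^1$ on each strip.

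Let $F_\infty$ be a limit. Testing against $\varphi_N$ and using (\ref{eq:steps}) shows that it is a nonnegative solution of the heat equation. By (\ref{eq:mass}) and (\ref{eq:tight}), the measure $F_\infty(s,\cdot)h$ has a mass $V'$ that is independent of $s$ and is a fixed positive multiple of $V_y$. This measure concentrates at the origin along a sequence $s'\to0$. A nonnegative solution dominates the solution with the same data at time $s'$ and zero boundary values. Letting $s'\to0$ gives $F_\infty(s,\cdot)\geq V'k_s$. Both sides have the same integral against $h$, so they are equal. This proves convergence.

For a canonical prefix $x$, the identity $\cW_x=\cR_x+\cS_x\cW$ multiplies the limit by $w(x)w(\cS_x)$, its long terms being negligible as above. For words from $0$ to $P$, apply the argument to the mirror images of the canonical words.
\epf

We now glue two paths together. From here on $n$ is a multiple of $3$, and $q_n=W_n(0,0)$. We first estimate the forbidden factors that gluing can create.

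\begin{lem}\label{lem:cross}
Consider closed paths $u_0fv_0$ of length $n$, with $u_0,v_0$ canonical and $f$ forbidden.
\begin{enumerate}
\item For given $f$, the pairs $(u_0,v_0)$ with $|u_0|,|v_0|\geq n/5$ have weight at most $Cn^{-\nu}$.
\item The triples with $|f|>n/10$ and $\sz f+|u_0v_0|>L$ have weight at most $\eps_Ln^{-1-\nu}$, where $\eps_L\to0$ as $L\to\infty$.
\end{enumerate}
\end{lem}
\pf
(1) There are at most $n$ choices of $|u_0|$. For each, Lemma~\ref{lem:upper} gives the bound $Cn^{-\nu/2}\cdot n^{-1-\nu/2}$.

(2) Let $a^-(f)=k$ and $b^+(f)=l$. If $k\geq l$, Lemma~\ref{lem:forb}(2) gives $f'=gx$, where $g$ has no $\rho$, $|g|\geq k$, and $x$ goes from $(0,b^+(g))$ to $(0,l)$ in the quadrant. Since $w_\lambda+w_\mu<1$, Lemma~\ref{lem:upper} shows that these forbidden words of length $j$ have weight at most $Ce^{-c(k+l)}j^{-1-\nu}$. If $l>k$, the same follows in mirror image from Lemma~\ref{lem:forb}(3).

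For given $k$ and $l$, the pairs $(u_0,v_0)$ of all lengths have weight at most $C$, by Lemma~\ref{lem:pairs}. So we may take for $\eps_L$ the tail of a convergent series.
\epf

\begin{lem}\label{lem:exists}
The sequence $n^{1+\nu}q_n$ converges.
\end{lem}
\pf
Consider the pairs $(u,v)$ of canonical words for which $uv$ is a closed path of length $n$ and $n/3\le|u|<2n/3$. Define the {\em mass} of a set of pairs to be $n^\nu$ times its weight. Call a pair {\em bad} if $uv$ is not canonical. The other pairs have mass $n^{1+\nu}q_n/3$.

By Lemma~\ref{lem:limit}, the mass of a set converges whenever membership depends on a bounded number of letters at the four ends of $u$ and $v$. So it suffices to approximate the bad pairs by such a set, up to arbitrarily small mass.

In a bad pair, $uv=u_0fv_0$ for a forbidden word $f$ that crosses the junction. There are at most $|f|$ places for the junction in $f$. By Lemmas~\ref{lem:cross} and \ref{lem:moments}(1), for large $L$ we may discard the pairs having such a factorization with $|f|>L$ and $|u_0v_0|>L$. The case $|f|\le L$ depends only on letters near the junction. It remains to treat $|u_0v_0|\le L$.

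\medskip
\noindent\textbf{The path keeps away from the boundary.}
Let $d(R)\le J$. Lemma~\ref{lem:ladder}(3) gives $\sum_{j\le N}m_j(R)\le CJ^2N^{2/3}$, so $m_N(R)\le CJ^2N^{-1/3}$. If also $|R|\le N^{1/2+\eps}$ and $j\geq2N$, Lemma~\ref{lem:upper} then gives
\[
m_j(R)\le CJ^2N^{-1/4}(N/j)^{\nu/2}.
\]

Suppose that $v$ visits such a point between $N$ and $2N$ steps from its end. The part after the visit has weight at most $CJ^2N^{-\nu/2}$, by (\ref{eq:occ}). The part of $v$ before it, summed over its possible lengths, has weight at most $CJ^2nN^{-1/4}(N/n)^{\nu/2}$. This follows from the last display if $N\le n/12$, and from the bound on $\sum m_j(R)$ otherwise. The word $u$ contributes at most $Cn^{-1-\nu/2}$. So these pairs have mass at most $CJ^4N^{-1/4}$, and visits by $u$ are symmetric.

Sum over dyadic $N$, and put $J_1=J^{20}$ and $J_2=J_1^{20}$. Apart from mass $O(1/J)$, the path has $d>J$ between times $J_1$ and $n-J_1$, and has $d>J_1$ between times $J_2$ and $n-J_2$.

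\medskip
\noindent\textbf{The word $\omega$ occurs near the end.}
Within the last $J_1$ letters, take the descent from the first time $A$ has height $J$ to the first time it has height $L$. Factor it as in Lemma~\ref{lem:ladder}, and note that $\omega\in\cC$. The descents with $a^-=J-L$ and no block equal to $\omega\beta$ have weight at most $Ce^{-c(J-L)}$, since the other blocks have total weight less than $1$ and exponential tails. By Lemmas~\ref{lem:free} and \ref{lem:upper}, the rest of the pair multiplies the mass by at most a power of $J_1$. So for large $J$ we may discard these pairs too.

\medskip
In each remaining pair, $uv=u_1\rho x\omega v_1$, where $a^\pm(x)=0$ and $|u_1|,|v_1|$ lie between $L$ and $J_1$. Call the part between times $J_2$ and $n-J_2$ the {\em middle}. Replace it by any path with the same endpoints on which $d>J_1$. This does not change $a^\pm(x)$ or $b^\pm(x)$, because $x$ starts with both heights at most $J_1$. If $uv=u_0fv_0$ with $|u_0v_0|\le L$, Lemma~\ref{lem:local} shows that every such replacement gives a non-canonical word.

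The condition that every such replacement is non-canonical depends only on the first and last $J_2$ letters. For the remaining pairs it implies that the pair is bad. Together with the case $|f|\le L$, it gives the required approximation.
\epf

\begin{lem}\label{lem:positive}
The limit of $n^{1+\nu}q_n$ is positive.
\end{lem}
\pf
Consider the pairs $(u,v)$ of canonical words, each of length at least $n/3$, for which $u\tau_Dv$ is a closed path of length $n$. By Lemma~\ref{lem:limit} their weight is asymptotic to $c_3n^{-\nu}$, where $c_3>0$ does not depend on $D$.

Any forbidden factor $f$ contains $\tau_D$. By Lemma~\ref{lem:cross}(1), the pairs with $|f|\le n/10$ have weight at most $C\Theta_Dn^{-\nu}$. Fix $D$ with $C\Theta_D<c_3/3$. By Lemma~\ref{lem:cross}(2), we can then fix $L$ so that the pairs with $|f|>n/10$ and $\sz f+|u_0v_0|>L$ have weight less than $c_3n^{-\nu}/3$.

For each other pair, either $u\tau_Dv$ is canonical, or it equals $u_0fv_0$ with $\sz f+|u_0v_0|\le L$. The first kind has weight at most $Cnq_n$. For the second, $\rho^{a^-(f)}f\mu^{b^+(f)}$ is a closed path whose length is within $L$ of $n$. Its class determines $f$ up to boundedly many choices. Appending $\rho\lambda\mu$ shows that $q_{j+3}\geq cq_j$, so the two kinds together have weight at most $Cnq_{n+3L}$. Hence $q_{n+3L}\geq cn^{-1-\nu}$ for large $n$.
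\epf

The last two lemmas give the result.

\begin{thm}\label{thm:main}
The number $s_n$ of permutations of length $n$ generated by two infinite stacks in series satisfies
\[
s_n\sim c_0\,\kappa^n\,n^{-1-\pi/\theta}
\]
for some $c_0>0$. Here $\kappa=1/(w_\rho w_\lambda w_\mu)$ for the critical weights of Section~\ref{sec:crit}. The angle $\theta\in(0,\pi)$ is given by $\cos\theta=-Q_{12}/\sqrt{Q_{11}Q_{22}}$, where $(Q_{ij})$ is the matrix of the form in Lemma~\ref{lem:cauchy}.
\end{thm}
\pf
Each permutation of length $n$ is generated by exactly one canonical closed path, which has weight $\kappa^{-n}$. So $s_n=\kappa^nq_{3n}$. Apply Lemmas~\ref{lem:exists} and \ref{lem:positive}.
\epf

It follows that the encoding used in \cite{ELR} for a first stack of depth two has no counterpart at infinite depth.

\begin{cor}
No unambiguous context-free language has exactly $s_n$ words of length $kn$ for all $n$, where $k\geq1$ is fixed.
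\end{cor}
\pf
Banderier and Drmota \cite{BD} proved that if the counting sequence of such a language is asymptotic to $c\kappa^nn^{-\alpha}$ along an arithmetic progression, then $\alpha\le3/2$. Here $\alpha>2$.
\epf

\begin{thebibliography}{99}

\bibitem{AAL}
M. Albert, M. Atkinson and S. Linton.
\newblock {\em Permutations generated by stacks and deques}. Ann. Comb. 14 (2010), 3--16.

\bibitem{ABM}
M. Albert and M. Bousquet-M\'elou.
\newblock {\em Permutations sortable by two stacks in parallel and quarter plane walks}. European J. Combin. 43 (2015), 131--164.

\bibitem{Anick}
D. Anick.
\newblock {\em On the homology of associative algebras}. Trans. Amer. Math. Soc. 296 (1986), 641--659.

\bibitem{BD}
C. Banderier and M. Drmota.
\newblock {\em Formulae and asymptotics for coefficients of algebraic functions}. Combin. Probab. Comput. 24 (2015), 1--53.

\bibitem{DW}
D. Denisov and V. Wachtel.
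\newblock {\em Random walks in cones}. Ann. Probab. 43 (2015), 992--1044.

\bibitem{Elder}
M. Elder.
\newblock {\em Permutations generated by a stack of depth 2 and an infinite stack in series}. Electron. J. Combin. 13 (2006), R68.

\bibitem{EG}
M. Elder and Y. K. Goh.
\newblock {\em Permutations sorted by a finite and an infinite stack in series}. \texttt{arXiv:1711.06040}.

\bibitem{ELR}
M. Elder, G. Lee and A. Rechnitzer.
\newblock {\em Permutations generated by a depth 2 stack and an infinite stack in series are algebraic}. Electron. J. Combin. 22 (2015). \texttt{arXiv:1407.4248}.

\bibitem{EPG}
A. Elvey Price and A. J. Guttmann.
\newblock {\em Permutations sortable by two stacks in series}. Adv. Appl. Math. 83 (2017), 81--96. \texttt{arXiv:1510.08663}.

\bibitem{Feller}
W. Feller.
\newblock {\em An introduction to probability theory and its applications}. Vol.~I, 3rd ed., and Vol.~II, 2nd ed. Wiley, 1968 and 1971.

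\bibitem{Kesten}
H. Kesten.
\newblock {\em On the number of self-avoiding walks}. J. Math. Phys. 4 (1963), 960--969.

\bibitem{Knuth}
D. Knuth.
\newblock {\em The art of computer programming}. Vols.~1 and 3. Addison-Wesley, 1968 and 1973.

\bibitem{MS}
N. Madras and G. Slade.
\newblock {\em The self-avoiding walk}. Birkh\"auser, 1993.

\bibitem{Max}
M. Murphy.
\newblock {\em Restricted permutations, antichains, atomic classes, and stack sorting}. Doctoral thesis, University of St Andrews, 2002.

\bibitem{PR}
A. Pierrot and D. Rossin.
\newblock {\em 2-stack sorting is polynomial}. Theory Comput. Syst. 60 (2017), 552--579.

\end{thebibliography}
\end{document}
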